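\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\pp}{\mathfrak p}
\newcommand{\typeF}{\mathtt F}
\newcommand{\typeFP}{\mathtt{FP}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

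\title[Finitely presented fibres]{Finitely presented fibres of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every arithmetic hyperbolic manifold of sufficiently large dimension $n$ has a finite cover whose fundamental group maps onto the integers with finitely presented kernel. In fact, the kernel can be taken to be of type $\typeF_k$ with $k=n/2-o(n)$; in even dimensions, $k=n/2$ is impossible. For closed odd-dimensional manifolds of simplest type, the kernel can also be made a rational Poincar\'e-duality group.

The epimorphisms come from random harmonic one-forms on congruence covers.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Agol \cite{Ago13} and Wise \cite{Wis21}, every finite-volume hyperbolic three-manifold has a finite cover that fibres over the circle. The Euler characteristic rules this out in even dimensions, but the same behaviour is conjectured in all odd dimensions \cite[Conjecture 4.8]{Kie25}.

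The conjecture can be phrased in terms of finiteness properties. Recall that a group is of type $\typeF_k$ if it has a classifying space with finite $k$-skeleton; type $\typeF_1$ means finitely generated, and type $\typeF_2$ means finitely presented. Let $M$ be a closed orientable hyperbolic $n$-manifold, and let $\phi\colon\pi_1(M)\to\Z$ be an epimorphism. If $n\geq7$ is odd, then $\phi$ is induced by a fibration if and only if $\ker\phi$ is of type $\typeF_{(n-1)/2}$, by results of Hillman--Kochloukova \cite{HK07}, Farrell \cite{Far71}, and Farrell--Jones \cite{FJ86}. If $n$ is even, then the middle $L^2$-Betti number prevents $\ker\phi$ from being of type $\typeF_{n/2}$. In either parity, the problem is to find virtual epimorphisms to $\Z$ whose kernels are of type $\typeF_k$ with $k$ as close to $n/2$ as possible.

There is a general theory for the homological side of this problem. Kielak \cite{Kie20} and Fisher \cite{Fis24} showed that, for RFRS groups, the existence of a virtual epimorphism with kernel of type $\typeFP_k(\K)$ is decided by the $L^2$-Betti numbers over the field $\K$. Fisher--Italiano--Kielak \cite{FIK25} proved that when all these numbers vanish and the group satisfies Poincar\'e duality, the kernel can be taken to be a Poincar\'e-duality group over $\K$. With $\K=\Q$, this applies to closed odd-dimensional arithmetic hyperbolic manifolds of simplest type, that is, those defined by quadratic forms. These methods do not see finite presentability, and the lack of a technique for establishing it is pointed out in both \cite{FIK25} and \cite{IMN26}.

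Above dimension three, the known finitely presented kernels for real hyperbolic manifolds come from particular right-angled polytopes. Italiano--Martelli--Migliorini \cite{IMM23} found a fibred $5$-manifold, and Guo \cite{Guo26} recently found fibred $7$-manifolds. There are further examples with finitely presented kernels in dimensions six to eight \cite{IMM24,IM25}, including a kernel of type $\typeF_3$ in dimension eight \cite{LMP24}. All of these manifolds have cusps. As far as we know, no closed example was available in any dimension above three, and no example of finite volume in any dimension above eight. We prove the following.

\begin{thmx}\label{main}
There is an absolute constant $C_0$ with the following property. Let $M$ be an arithmetic hyperbolic $n$-manifold, closed or cusped, and let $k$ be an integer with
\begin{equation}\label{range}
1\leq k\leq \frac n2-C_0(n\log n)^{2/3}.
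\end{equation}
There exist a finite-index subgroup $\Gamma_0\leq\pi_1(M)$ and an epimorphism $\phi\colon\Gamma_0\to\Z$ such that $\ker\phi$ is of type $\typeF_k$.
\end{thmx}

In particular, from some dimension on, every arithmetic hyperbolic manifold virtually algebraically fibres with finitely presented kernel. The manifold need not be of simplest type, and the proof uses neither cube complexes nor the RFRS property. When that property is available, the result combines with those of \cite{FIK25}.

\begin{thmx}\label{main pd}
In Theorem \ref{main}, suppose that $M$ is closed and of simplest type. One can choose $\Gamma_0$, $\phi$, and an integer $N\geq1$ so that $\ker\phi$ is of type $\typeF_k$ and, in addition,
\begin{enumerate}
\item if $n$ is odd, $\ker\phi$ is an orientable Poincar\'e-duality group of dimension $n-1$ over $\Z[1/N]$;
\item if $n$ is even, $\ker\phi$ is of type $\typeFP_{n/2-1}(\Z[1/N])$ but not of type $\typeFP_{n/2}(\Q)$.
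\end{enumerate}
\end{thmx}

Finitely presented non-hyperbolic subgroups of hyperbolic groups were discovered by Brady \cite{Bra99}, and Llosa Isenrich--Py \cite{LP24} found them in cocompact complex hyperbolic lattices. We obtain them in real hyperbolic lattices.

\begin{corx}\label{main nonhyp}
If $M$ is a closed arithmetic hyperbolic $n$-manifold and $k$ satisfies \eqref{range}, then $\pi_1(M)$ has a subgroup of type $\typeF_k$ that is not hyperbolic.
\end{corx}

Theorem \ref{main} also gives the positive-characteristic version of the Singer conjecture for these manifolds in all but $o(n)$ degrees.

\begin{corx}\label{main singer}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold with RFRS fundamental group, and let $k$ satisfy \eqref{range}. For every field $\K$ we have $\beta^{(2)}_i(\pi_1(M);\K)=0$ whenever $i\leq k$ or $i\geq n-k$.
\end{corx}

We do not obtain a fibration: the degrees within $C_0(n\log n)^{2/3}$ of the middle are beyond our method. We have not computed $C_0$, and the results say nothing in small dimensions.

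\subsection*{Outline of the arguments}

A closed Morse one-form with no zeroes of index at most $k$ or at least $n-k$ leads to a kernel of type $\typeF_k$. Llosa Isenrich--Py \cite{LP24} exploit this for complex hyperbolic manifolds, where the real part of a holomorphic one-form has zeroes of the middle index only. We replace complex analysis by chance. The derivative of a random harmonic one-form is close to a traceless Gaussian symmetric matrix, and when $n$ is large such a matrix is extremely likely to have nearly $n/2$ eigenvalues of each sign.

We build the random form from translates of a single harmonic form under the commensurator. Such translates are a classical source of cohomology (see for instance \cite{Ago06}). The spectral gap of a Hecke operator, as in \cite{COU01}, gives control of the covariance up to distance $3R$ on a cover of degree $e^{O(R)}$ (Proposition \ref{hecke}).

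The cover is so large that the form should still be expected to have zeroes of unwanted index, and so we do not use Morse theory directly. Instead, we write the form as $df$ on $\Hn$ and push $k$-dimensional polyhedra towards the sphere at infinity in small steps. At each step $f$ gains an amount governed by the $(k+3)$rd largest eigenvalue of its Hessian (Lemma \ref{step}); the procedure resembles the game of Kohn--Serfaty \cite{KS06} for curvature flow. What matters is then the total gain along a trajectory. In unit time a trajectory has $e^{Cn\log n}$ essentially different continuations, and for $k$ as in \eqref{range} the concentration of the eigenvalues outweighs this. Consequently the endpoints of unsuccessful trajectories form small clusters everywhere in the cover (Proposition \ref{good exists}), and a polyhedron can be moved around these clusters at a negligible cost (Proposition \ref{push}). Renz's criterion finishes the proof.

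A related high-dimensional phenomenon was found by Ding--Gwynne--Zhuang \cite{DGZ24}, who showed that the thick points of the log-correlated Gaussian field contain paths. We do not use their results.

\section{Preliminaries}

\subsection{Conventions}

Throughout, $n$ and $k$ satisfy \eqref{range}. We will take $C_0$ large, which forces $n$ to be large. The letters $c$ and $C$ denote positive absolute constants that may change from line to line and do not depend on $C_0$.

The construction involves an integer $R$ that tends to infinity once everything else has been fixed. The symbols $O(\cdot)$ and $o(\cdot)$ refer to this limit, and the implied constants may depend on $n$ and on the lattice.

Tensors carry the Hilbert--Schmidt norm $|\cdot|$. The eigenvalues of a symmetric form $A$ on an $n$-dimensional Euclidean space are written as
\[\mu_1(A)\geq\dots\geq\mu_n(A).\]
By the Hoffman--Wielandt inequality, $A\mapsto(\mu_i(A))_i\in\R^n$ is $1$-Lipschitz. We denote the space of traceless symmetric forms by $\Sym_0$.

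\subsection{Characters and finiteness properties}

Let a group $\Gamma$ act freely, properly, and cocompactly on a contractible manifold $X$, possibly with boundary. Let $S(\Gamma)=\mathrm H^1(\Gamma;\R)\smallsetminus\{0\}$. Given $\phi\in S(\Gamma)$, take a continuous $f\colon X\to\R$ with $f(\gamma x)=f(x)+\phi(\gamma)$. By definition, $\phi$ lies in $\Sigma^k(\Gamma)$ if there is $\lambda\geq0$ such that for all $j<k$, every map $S^j\to f^{-1}[0,\infty)$ is null-homotopic in $f^{-1}[-\lambda,\infty)$. This does not depend on $X$ or $f$, and it is clearly inherited by restrictions of $\phi$ to finite-index subgroups.

\begin{thm}[Renz \cite{Ren88}, see also \cite{BG03}]\label{renz}
The set $\Sigma^k(\Gamma)$ is open in $S(\Gamma)$. The kernel of an epimorphism $\phi\colon\Gamma\to\Z$ is of type $\typeF_k$ if and only if both $\phi$ and $-\phi$ lie in $\Sigma^k(\Gamma)$.
\end{thm}

\subsection{Hyperbolic space}

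A \emph{chart} is an isometric identification of $\Hn$ with the upper half-space $\R^{n-1}\times(0,\infty)$, and its \emph{centre} is the point $(0,1)$. In a chart,
\begin{equation}\label{distance}
\cosh d\big((x,t),(x',t')\big)=1+\frac{|x-x'|^2+(t-t')^2}{2tt'}.
\end{equation}
The open horoball based at $y\in\R^{n-1}$ of Euclidean diameter $\delta$ is given by $|x-y|^2+t^2<\delta t$. Two disjoint horoballs with data $(y,\delta)$ and $(y',\delta')$ are at distance $\log(|y-y'|^2/\delta\delta')$.

For a torsion-free lattice $\Gamma$, we fix an invariant family of open horoballs with disjoint closures, one for each parabolic fixed point. For $r\geq0$, let $X_r$ be the complement of these horoballs after each has been shrunk by distance $r$. The space $X_r$ is contractible and $\Gamma$-cocompact, and its closed $r'$-neighbourhood is $X_{r+r'}$. If $\Gamma$ is cocompact then $X_r=\Hn$, and every mention of horoballs below can be ignored.

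\subsection{Harmonic forms}

A \emph{harmonic form} will be a one-form $\omega=df$ on $\Hn$ with $f$ a harmonic function. Its derivative $(\nabla\omega)_z$ is the Hessian of $f$ at $z$, and lies in $\Sym_0$. We put
\[
\|\omega\|_z^2=\frac1{\vol B(z,1)}\int_{B(z,1)}|\omega|^2.
\]
We need the usual interior estimates, with constants polynomial in $n$.

\begin{lem}\label{interior}
There is an absolute constant $a\geq1$ such that for all $n\geq6$, every harmonic form $\omega$ satisfies
\[
|\omega|+|\nabla\omega|+|\nabla^2\omega|\leq n^a\|\omega\|_z\quad\text{on the closed ball }B(z,1/n).
\]
\end{lem}
\begin{proof}
Let $V_1,\dots,V_n$ be the infinitesimal transvections in the directions of an orthonormal basis at $z$. On $B(z,1)$ we have
\[|v|\leq\Big|\sum v_iV_i\Big|\leq\cosh(1)|v|\quad\text{for all }v\in\R^n,\]
and $|\nabla V_i|,|\nabla^2V_i|\leq Cn$. It is therefore enough to bound the functions $u=V_{i_1}\cdots V_{i_j}f$, with $1\leq j\leq3$, by $n^C\|\omega\|_z$.

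These functions are harmonic, since the $V_i$ are Killing fields. Applying the Caccioppoli inequality
\[
\int_{B(z,r-1/n)}|du|^2\leq4n^2\int_{B(z,r)}u^2
\]
at most twice gives $\int_{B(z,1-2/n)}u^2\leq n^C\int_{B(z,1)}|\omega|^2$. For $y\in B(z,1/n)$, the value $u(y)$ is the mean of $u$ over $B(y,1-3/n)$. Finally, the logarithmic derivative of $\vol B(z,r)$ is at most $n\coth r$, and so $\vol B(z,1)\leq C\vol B(y,1-3/n)$.
\end{proof}

\subsection{Gaussian vectors}

If $\xi$ is a standard Gaussian vector in a finite-dimensional Euclidean space and $Y$ is an $L$-Lipschitz function of $\xi$, then the variance of $Y$ is at most $L^2$, and
\begin{equation}\label{concentration}
\Prob(Y\leq\E Y-r)\leq\exp(-r^2/2L^2)\quad\text{for all }r\geq0;
\end{equation}
see \cite[Theorems 3.20 and 5.6]{BLM13}.

\begin{lem}\label{goe}
Let $Z$ be a standard Gaussian vector in $\Sym_0$. For $i\leq n/2$ we have $\E\mu_i(Z)\geq c(n-2i)/\sqrt n-2$.
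\end{lem}
\begin{proof}
Adding an independent centred Gaussian multiple of the identity to $Z$ gives a standard Gaussian vector $W$ in the space of all symmetric matrices, and $m_j:=\E\mu_j(W)=\E\mu_j(Z)$. The matrix $\sqrt{2/n}\,W$ is sampled from the Gaussian orthogonal ensemble, whose density of states is bounded uniformly in $n$ (see for example \cite[Theorem 1(3)]{APS17}). That is, the expected number of eigenvalues of $W$ in an interval $J$ is at most $C\sqrt n\,|J|$.

By symmetry $m_{n+1-j}=-m_j$, and hence $|m_j|\leq m_i$ for $i\leq j\leq n+1-i$. Each $\mu_j(W)$ has variance at most $1$, so for these $j$ it lies in $[-m_i-2,m_i+2]$ with probability at least $3/4$. Thus $n-2i\leq C\sqrt n\,(m_i+2)$.
\end{proof}

\subsection{Arithmetic lattices}\label{sec arithmetic}

Let $G=\mathrm{Spin}(n,1)$. Arithmeticity of $M$ means that there are a totally real number field $F$ and a simply connected, absolutely almost simple $F$-group $\mathbf G$, with $\mathbf G(F\otimes_\Q\R)$ the product of $G$ and a compact group, whose congruence subgroups act on $\Hn$ as lattices commensurable with $\pi_1(M)$.

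\begin{thm}[Millson, Li, Li--Millson, Raghunathan--Venkataramana \cite{Mil76,Li92,LM93,RV93}]
If $n\neq3,7$, then $\mathbf G(F)$ has a congruence subgroup with positive first Betti number.
\end{thm}

We fix such a subgroup $\Gamma$, and take it to be torsion-free and principal. There is a non-zero $\Gamma$-invariant harmonic form $\alpha$ that is square-integrable on $\Gamma\backslash\Hn$. In the closed case this is Hodge theory. In the cusped case it holds because the $L^2$-harmonic forms compute the real cohomology in degrees below $(n-1)/2$, see \cite{MP90}. We normalise $\alpha$ so that the mean of $|\alpha|^2$ over $\Gamma\backslash\Hn$ is $n$.

The form $\alpha$ lies in $L^4(\Gamma\backslash\Hn)$. Indeed, place a cusp at infinity in a chart. A primitive of $\alpha$ is the sum of a linear function of $x$ and a harmonic function periodic in $x$. Square-integrability excludes the term $t^{n-1}$ and the exponentially growing terms from the Fourier expansion of the latter. Hence $|\alpha|/t$ is bounded in the cusp, while the volume form is $t^{-n}\,dx\,dt$ and $n\geq6$.

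\section{Main tools}

\subsection{The invariant covariance}

For tangent vectors $v$ and $w$ of $\Hn$, possibly at different points, we define
\[
\kappa(v,w)=\int_{\Gamma\backslash G}\alpha(gv)\alpha(gw)\,dg,
\]
where $dg$ is the invariant probability measure.

\begin{lem}\label{ideal}\leavevmode
\begin{enumerate}
\item For unit vectors $v$ at $x$ and $w$ at $y$ we have $\kappa(v,v)=1$ and $|\kappa(v,w)|\leq4e^{-d(x,y)}$.
\item For every $z\in\Hn$, as operators on $\Sym_0$,
\[
\int_{\Gamma\backslash G}(\nabla g^*\alpha)_z\otimes(\nabla g^*\alpha)_z\,dg=\sigma^2\id,\qquad\text{where }\sigma^2=\frac{2n}{n+2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Fix $o\in\Hn$ and define $b\colon\Hn\to L^2(\Gamma\backslash G)$ by $b(x)(g)=\int_{go}^{gx}\alpha$. Lemma \ref{interior} justifies differentiating under the integral sign, so $b$ is a smooth harmonic map, and $\kappa(v,w)=\langle db(v),db(w)\rangle$. Since $G$ is transitive on unit vectors, our normalisation gives $\kappa(v,v)=1$, and so $|db|^2=n$. Since $G$ is transitive on pairs of points at a given distance,
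\[\tfrac12\|b(x)-b(y)\|^2=\psi(d(x,y))\]
for some function $\psi$. Taking the Laplacian in $y$ yields
\[\psi''(r)+(n-1)\coth(r)\psi'(r)=n.\]
Solving this and substituting $\sinh r'=\tau\sinh r$, we get
\[
\psi'(r)=\frac n{\sinh^{n-1}r}\int_0^r\sinh^{n-1}r'\,dr'=n\int_0^1\frac{\tau^{n-1}\sinh r}{(1+\tau^2\sinh^2r)^{1/2}}\,d\tau .
\]

The form $\kappa$ is minus the mixed second derivative of $\psi(d(x,y))$. After parallel transport along the geodesic from $x$ to $y$, of length $r$, it is diagonal, with entry $\psi''(r)$ along the geodesic and $\psi'(r)/\sinh r$ in the orthogonal directions. As $1+\tau^2\sinh^2r\geq\tau^2\cosh^2r$, we have
\begin{align*}
0\leq\frac{\psi'(r)}{\sinh r}&\leq\frac n{(n-1)\cosh r},\\
0\leq\psi''(r)&=n\int_0^1\frac{\tau^{n-1}\cosh r}{(1+\tau^2\sinh^2r)^{3/2}}\,d\tau\leq\frac n{(n-3)\cosh^2r}.
\end{align*}
This proves (1).

The operator in (2) is symmetric and commutes with the irreducible action of $\mathrm{SO}(n)$ on $\Sym_0$, so it is scalar. Its trace is $|\nabla db|^2$. Bochner's formula reads
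\[0=\tfrac12\Delta|db|^2=|\nabla db|^2-(n-1)|db|^2,\]
so the trace is $n(n-1)$. We divide by $\dim\Sym_0=(n-1)(n+2)/2$.
\end{proof}

\subsection{Hecke averaging}

We now approximate $\kappa$ using forms that live on a single finite cover. The bound on the degree of the cover is essential.

\begin{prop}\label{hecke}
For every large $R$ there exist a subgroup $\Gamma_R\leq\Gamma$ of index $e^{O(R)}$ and a finite family $(\omega_i)_{i\in I}$ of $\Gamma_R$-invariant harmonic forms such that
\[
\Big|\sum_{i\in I}\omega_i(v)\omega_i(w)-\kappa(v,w)\Big|\leq e^{-R}
\]
for all unit vectors $v$ and $w$ at points $x,y\in X_{20R}$ with $d(x,y)\leq3R$.
\end{prop}
\begin{proof}
The group $\mathbf G$ is quasi-split at almost all primes, so we may pick a prime $\pp$ of $F$ for which $G_\pp=\mathbf G(F_\pp)$ has rank at least two. Then $G_\pp$ has property (T). Let $U\leq G_\pp$ be the compact open subgroup giving the congruence condition for $\Gamma$ at $\pp$, and let $\Lambda\leq\mathbf G(F)$ be defined by the conditions at all the other primes. Then $\Lambda$ is a lattice in $G\times G_\pp$, and $\Lambda\cap U=\Gamma$. By strong approximation \cite[Theorem 7.12]{PR94}, $\Lambda$ is dense in each factor. Hence $G_\pp$ acts ergodically on $\Lambda\backslash(G\times G_\pp)$, and the $U$-invariant functions on this space are the functions on $\Gamma\backslash G$.

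Choose a compact symmetric generating set $S=USU$ of $G_\pp$ containing $U$, and let $T$ be the operator of averaging over $S$. By property (T), it has norm $\theta<1$ on the orthogonal complement of the constants in $L^2(\Gamma\backslash G)$, see \cite[Proposition G.4.2]{BHV08}. For $m\geq1$, write $S^m$ as a finite disjoint union of cosets $\lambda_i^{-1}U$ with $\lambda_i\in\Lambda$ and $i\in I$. There are probability weights $p_i$ such that
\[T^m\Psi(g)=\sum_{i\in I}p_i\Psi(\lambda_ig)\]
for every function $\Psi$ on $\Gamma\backslash G$. We put $\omega_i=\sqrt{p_i}\,\lambda_i^*\alpha$.

In a fixed matrix realisation of $\mathbf G$, the entries of $\lambda_i^{\pm1}$ have $\pp$-adic valuation at least $-O(m)$. Therefore, for a suitable $j=O(m)$, every $\lambda_i$ conjugates the congruence subgroup of $\Gamma$ of level $\pp^j$ into $\Lambda\cap U=\Gamma$. This subgroup has index $e^{O(m)}$ and preserves all the forms $\omega_i$.

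Let $\mathcal E=\sum_i\omega_i\otimes\omega_i-\kappa$. For unit vectors $v,w$, put $\Psi(g)=\alpha(gv)\alpha(gw)$. Then $\mathcal E(gv,gw)=T^m\Psi(g)-\int\Psi$. Thus $\mathcal E$ is invariant under the diagonal action of $\Gamma$, and
\[
\int_{\Gamma\backslash G}\mathcal E(gv,gw)^2\,dg\leq\theta^{2m}\|\Psi\|_{L^2}^2=O(\theta^{2m})
\]
uniformly in $v$ and $w$, because $\alpha\in L^4$. Summing over orthonormal bases and integrating in polar coordinates gives
\[
\int_{x\in\Gamma\backslash\Hn}\int_{y\in B(x,3R+2)}|\mathcal E_{x,y}|^2\leq e^{O(R)}\theta^{2m}.
\]

Now take $x$ and $y$ as in the statement. Since $\mathcal E$ is a harmonic form in each variable, two applications of Lemma \ref{interior} bound $|\mathcal E_{x,y}|^2$ by $O(1)$ times the integral of $|\mathcal E|^2$ over $B(x,1)\times B(y,1)$. The point $x$ is within $O(R)$ of a fixed $\Gamma$-orbit, so $B(x,1)$ maps to $\Gamma\backslash\Hn$ with multiplicity $e^{O(R)}$. We conclude that $|\mathcal E_{x,y}|^2\leq e^{O(R)}\theta^{2m}$, with the implied constant independent of $m$. It remains to take $m$ to be a sufficiently large fixed multiple of $R$.
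\end{proof}

\subsection{Moving polyhedra}\label{sec moving}

This subsection is deterministic. We fix a step length $\rho\in[n^{-a-3},n^{-a-2}]$ such that $(\cosh\rho)^q=e$ for an integer $q$, and we put $D=\coth(\rho/2)$. Note that
\begin{equation}\label{constants}
2\rho n^a\leq1/n,\qquad D\leq n^C,\qquad q\rho^2/2\geq1.
\end{equation}
Given a harmonic form $\omega=df$, we define a function $s\colon\Hn\to\R$ by
\[
s(z)=\mu_{k+3}\big((\nabla\omega)_z\big)-\rho\sup_{B(z,\rho)}|\nabla^2\omega|-2.
\]
We fix a chart and a compact polyhedron $P$ of dimension at most $k$.

\begin{lem}\label{step}
For every $t>0$ and every Lipschitz map $x\colon P\to\R^{n-1}$, there is a Lipschitz map $x'\colon P\to\R^{n-1}$ such that, at every point of $P$,
\[
|x'-x|=t\tanh\rho\qquad\text{and}\qquad f\Big(x',\frac t{\cosh\rho}\Big)\geq f(x,t)+\frac{\rho^2}2\,s(x,t).
\]
\end{lem}
\begin{proof}
Write $z(p)=(x(p),t)$, and identify the horizontal subspace at $z(p)$ with $\R^{n-1}$ using the orthonormal frame $(t\,\partial/\partial x_i)_i$. Let the vector $h(p)$ and the symmetric matrix $A(p)$ represent the restrictions of $\omega$ and $\nabla\omega$ to this subspace, and put
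\[\nu(p)=\mu_{k+3}\big((\nabla\omega)_{z(p)}\big)-1.\]
All three are Lipschitz in $p$. Since $k<n-1$, there is a vector $h_0$ outside the image of $h$ with $|h_0|\leq\rho/2$. Let $\Pi(p)$ be the orthogonal projection of $\R^{n-1}$ onto $(h(p)-h_0)^\perp$, and let $A_+(p)$ be the positive part of the symmetric matrix
\[\Pi(p)\big(A(p)-\nu(p)\id\big)\Pi(p).\]
Taking the positive part is the nearest-point projection to a convex cone, so $A_+$ is Lipschitz. The form $\nabla\omega-\nu(p)\id$ is positive definite on a subspace of $T_{z(p)}\Hn$ of dimension $k+3$, and the image of $\Pi(p)$ has codimension two in $T_{z(p)}\Hn$. Hence $A_+(p)$ has rank at least $k+1$.

We claim that $\bigcup_{p\in P}\ker A_+(p)$ has measure zero in $\R^{n-1}$. Near any point of $P$, some fixed minor of $A_+$ of size $k+1$ is invertible. There, the equation $A_+(p)v=0$ expresses $k+1$ coordinates of $v$ as locally Lipschitz functions of $p$ and of the other $n-2-k$ coordinates. So the union is covered by countably many Lipschitz images of sets of dimension at most $n-2$, which proves the claim.

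Pick $v_0$ outside this union, and set $v(p)=A_+(p)v_0/|A_+(p)v_0|$. This unit vector is Lipschitz in $p$. It is a combination of eigenvectors with positive eigenvalues, all of which lie in the image of $\Pi(p)$. Therefore
\[
\nabla\omega(v,v)>\nu\qquad\text{and}\qquad|\omega(v)|=|\langle h_0,v\rangle|\leq\rho/2.
\]
The geodesic of length $\rho$ leaving $z(p)$ in the direction $v(p)$ ends at $(x'(p),t/\cosh\rho)$, where $x'=x+t\tanh(\rho)v$. By Taylor's formula, the increment of $f$ along it is at least
\[
-\frac{\rho^2}2+\frac{\rho^2}2\nu(p)-\frac{\rho^3}6\sup_{B(z(p),\rho)}|\nabla^2\omega|\geq\frac{\rho^2}2\,s(z(p)).\qedhere
\]
\end{proof}

\begin{dfn}
For $y\in\R^{n-1}$ and $j\geq0$ let
\[
Q_j(y)=\{(x,t): |x-y|\leq De^{-j},\ e^{-j-1}\leq t\leq e^{-j}\}.
\]
We say that $y$ is \emph{bad} (for $\omega$, in the given chart) if
\[\sum_{j=0}^{R-1}\,\inf_{Q_j(y)}s<R.\]
\end{dfn}

\begin{cor}\label{walk}
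For every Lipschitz map $x\colon P\to\R^{n-1}$ there is a Lipschitz map $y\colon P\to\R^{n-1}$ with $|y-x|\leq D$ such that
\[f(y(p),e^{-R})\geq f(x(p),1)+R\]
whenever $y(p)$ is not bad.
\end{cor}
\begin{proof}
Starting from $x_0=x$ at height $1$, apply Lemma \ref{step} repeatedly to get maps $x_i$ at heights $t_i=e^{-i/q}$, and put $y=x_{qR}$. Summing a geometric series gives
\[|y-x_i|\leq\frac{t_i\tanh\rho}{1-1/\cosh\rho}=Dt_i.\]
Hence $(x_i(p),t_i)\in Q_j(y(p))$ for $jq\leq i<(j+1)q$. The total increment of $f$ is therefore at least $\frac{q\rho^2}2\sum_{j=0}^{R-1}\inf_{Q_j(y(p))}s$, and we use \eqref{constants}.
\end{proof}

To avoid the bad points, we will use the standard device of merging balls.

\begin{lem}\label{avoid}
Let $W\subset\R^{n-1}$ be a bounded set such that no closed ball of radius $4R^3$ contains more than $R$ points of $W$ at mutual distances at least $R^2$. For every Lipschitz map $x\colon P\to\R^{n-1}$ there is a Lipschitz map $x'$ with $|x'-x|\leq2R^3+1$ whose image is at distance at least $R^2$ from $W$.
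\end{lem}
\begin{proof}
Let $W_0$ be a maximal $R^2$-separated subset of $W$; it is finite. Start with the closed balls of radius $2R^2$ about the points of $W_0$. Whenever two balls in the collection meet, replace them by a ball that contains both and whose radius is the sum of their radii. A ball formed from $m$ of the original ones has radius $2mR^2$ and contains at least $m$ points of $W_0$. We always have $m\leq R$: merging two balls that satisfy this bound gives a ball of radius at most $4R^3$, to which the hypothesis applies.

The process ends with disjoint balls of radius at most $2R^3$. Translate $x$ by a generic vector of length at most $1$, so that it misses their centres. Then, within each ball, project radially to the boundary. The resulting map stays at distance at least $2R^2$ from $W_0$.
\end{proof}

\section{Random harmonic forms}

We will now show that a random combination of the forms from Proposition \ref{hecke} has few bad points, in all charts at once.

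\begin{dfn}
A $\Gamma_R$-invariant harmonic form $\omega$ is \emph{$R$-good} if
\begin{enumerate}
\item[(G1)] $|\omega|\leq R^{2/3}$ on $X_{19R}$, and
\item[(G2)] in no chart with centre in $X_{15R}$ are there $R$ bad points in the ball $\{|y|\leq R^4\}$ at mutual distances at least $R^2$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{good exists}
Let $\xi$ be a standard Gaussian vector in $\R^I$, and put $\omega=\sum_{i\in I}\xi_i\omega_i$. If $C_0$ is a sufficiently large absolute constant, then $\omega$ is $R$-good with probability $1-o(1)$.
\end{prop}
\begin{proof}
We proceed in five steps.

\smallskip\noindent\textit{Step 1: covariances.}
For $w\in X_{19R}$, consider the linear maps
\[
L_w\colon\xi\mapsto\omega|_{B(w,1)}\qquad\text{and}\qquad A_w\colon\xi\mapsto(\nabla\omega)_w\in\Sym_0,
\]
where the target of $L_w$ is the space of square-integrable one-forms on $B(w,1)$ with the norm $\|\cdot\|_w$. By Lemma \ref{interior}, there is an operator $J_w$ on this space, of norm at most $n^a$, that sends every harmonic form to its derivative at $w$. Thus $A_w=J_wL_w$.

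The operator $L_wL_{w'}^*$ has integral kernel $\sum_i\omega_i\otimes\omega_i$ with respect to the normalised volume measures. By Proposition \ref{hecke} and Lemma \ref{ideal}(1),
\begin{equation}\label{cov L}
\|L_wL_{w'}^*\|\leq Ce^{-d(w,w')}+e^{-R}\qquad\text{if }d(w,w')\leq3R-2,
\end{equation}
and $\E\|\omega\|_w^2\leq2n$. Moreover, $L_wL_w^*$ is within $e^{-R}$ of the operator with kernel $\kappa$. Composing with $J_w$ and $J_w^*$ and using Lemma \ref{ideal}(2), we get
\begin{equation}\label{cov diag}
A_wA_w^*=\sigma^2\id+o(1)
\end{equation}
uniformly in $w$. Since $\sigma^2<2$, it follows that for large $R$,
\begin{equation}\label{cov A}
\|A_wA_{w'}^*\|\leq\min\big\{2,\ n^{2a}\|L_wL_{w'}^*\|\big\}.
\end{equation}

\smallskip\noindent\textit{Step 2: condition \textup{(G1)}.}
Modulo $\Gamma_R$, the set $X_{19R}$ is covered by $e^{O(R)}$ balls of radius $O(R)$, and hence by $e^{O(R)}$ balls $B(w,1/n)$ with $w\in X_{19R}$. On such a ball, $|\omega|\leq n^a\|\omega\|_w$. As a function of $\xi$, the right-hand side has mean $O(1)$, and it has Lipschitz constant $O(1)$ by \eqref{cov L}. By \eqref{concentration}, it exceeds $R^{2/3}$ with probability at most $\exp(-R^{4/3}/O(1))$. A union bound shows that (G1) holds with probability $1-o(1)$.

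\smallskip\noindent\textit{Step 3: discretising \textup{(G2)}.}
Put $\ell=\lfloor(n/2-k-2)/2\rfloor$. By \eqref{range},
\begin{equation}\label{ell}
\ell\geq\tfrac13C_0(n\log n)^{2/3}.
\end{equation}
We define
\[
\Phi(A)=\frac1\ell\sum_{i=k+3}^{k+2+\ell}\mu_i(A)\qquad\text{and}\qquad Y_w=\Phi(A_w\xi)-\frac1n\|L_w\xi\|-2.
\]
The function $\Phi$ is $\ell^{-1/2}$-Lipschitz, and $\Phi\leq\mu_{k+3}$. If $d(z,w)\leq\rho$, then comparing the Hessians at $z$ and $w$ by parallel transport gives
\begin{equation}\label{s and Y}
s(z)\geq\mu_{k+3}(A_w\xi)-2\rho\sup_{B(w,2\rho)}|\nabla^2\omega|-2\geq Y_w,
\end{equation}
by Lemma \ref{interior} and \eqref{constants}.

Fix a maximal $\rho$-separated set $\mathcal N\subset\Hn$. Comparing volumes, a ball of radius $r$ contains at most $(Ce^r/\rho)^n$ points of $\mathcal N$. Fix also a set $\Omega\subseteq X_{15R}$ that is covered by $e^{O(R)}$ unit balls and satisfies $\Gamma_R\Omega=X_{15R}$.

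An \emph{array} is a family $\mathbf w=(w_{ij})$ of points of $\mathcal N$, indexed by $1\leq i\leq R$ and $0\leq j<R$, with the following property: in some chart with centre in $\Omega$, there are points $y_1,\dots,y_R$ in $\{|y|\leq R^4\}$ at mutual distances at least $R^2$ such that each $w_{ij}$ is within $\rho$ of $Q_j(y_i)$. This notion does not depend on $\xi$. We put
\[Y_{\mathbf w}=\sum_{i,j}Y_{w_{ij}}.\]
Suppose that (G2) fails. Since $s$ is $\Gamma_R$-invariant, it fails in a chart with centre in $\Omega$. By the definition of bad points and \eqref{s and Y}, there is then an array with $Y_{\mathbf w}<R^2$.

By \eqref{distance} and the bound $D\leq n^C$, every array has the following properties when $R$ is large:
\begin{enumerate}
\item[(a)] each $w_{ij}$ is within $j+O(\log R)$ of the centre of the chart, so the points lie in $X_{17R}$ and are within $3R-2$ of one another;
\item[(b)] $d(w_{ij},w_{i,j+1})\leq C\log n$;
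\item[(c)] $d(w_{ij},w_{ij'})\geq|j-j'|-2$;
\item[(d)] $e^{-d(w_{ij},w_{i'j'})}\leq CR^{-4}$ whenever $i\neq i'$.
\end{enumerate}
By (a), there are $e^{O(R)}$ possibilities for $w_{10}$, and then $R^{O(1)}$ for each other $w_{i0}$. By (b), given $w_{ij}$ there are at most $e^{Cn\log n}$ possibilities for $w_{i,j+1}$. For large $R$, the number of arrays is therefore at most
\begin{equation}\label{entropy}
\exp(CR^2n\log n).
\end{equation}
The constant here is absolute: the lattice only contributes $O(R\log R)$ to the exponent.

\smallskip\noindent\textit{Step 4: a single array.}
Fix an array $\mathbf w$, and let $\mathbf L$ and $\mathbf A$ be the linear maps from $\R^I$ to the orthogonal sums of the respective targets, with components $L_{w_{ij}}$ and $A_{w_{ij}}$. The norm of a self-adjoint block operator is at most the largest sum of the norms of the blocks in a row. Hence (a), (c), (d), and \eqref{cov L} give
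\[
\|\mathbf L\|^2=\|\mathbf L\mathbf L^*\|\leq\sum_{j\in\Z}Ce^{-|j|}+R^2(CR^{-4}+e^{-R})\leq C.
\]
In the same way, \eqref{cov A} gives
\[
\|\mathbf A\|^2\leq\sum_{j\in\Z}\min\{2,Cn^{2a}e^{-|j|}\}+o(1)\leq C\log n.
\]
The array has $R^2$ entries, so by the Cauchy--Schwarz inequality the Lipschitz constant of $Y_{\mathbf w}$, as a function of $\xi$, is at most
\[
R\Big(\frac{\|\mathbf A\|}{\sqrt\ell}+\frac{\|\mathbf L\|}n\Big)\leq CR\sqrt{\frac{\log n}\ell}.
\]

Next we bound the mean. Let $Z$ be as in Lemma \ref{goe}. Every index in the definition of $\Phi$ is at most $n/2-\ell$, so $\E\Phi(Z)\geq c\ell/\sqrt n-2$. The vector $A_w\xi$ has the law of $(A_wA_w^*)^{1/2}Z$, so \eqref{cov diag} gives
\[\E\Phi(A_w\xi)=\sigma\E\Phi(Z)+o(1).\]
We also have $\sigma\geq1$ and $\E\|L_w\xi\|\leq\sqrt{2n}\leq n$. By \eqref{ell}, $\ell/\sqrt n\geq C_0/3$. So for $C_0$ large we can absorb the additive constants, and
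\[\E Y_{\mathbf w}-R^2\geq cR^2\ell/\sqrt n.\]
Now \eqref{concentration} yields
\begin{equation}\label{cost}
\Prob(Y_{\mathbf w}<R^2)\leq\exp\Big(-\frac{cR^2\ell^3}{n\log n}\Big).
\end{equation}

\smallskip\noindent\textit{Step 5: the union bound.}
Combining \eqref{ell}, \eqref{entropy}, and \eqref{cost}, we see that (G2) holds outside an event of probability at most
\[\exp\big((C-cC_0^3)R^2n\log n\big).\]
We choose $C_0$ so large that $cC_0^3>C$, and this probability tends to zero.
\end{proof}

\section{Virtual algebraic fibring}

\subsection{Good forms}

In this subsection $R$ is large, $\omega=df$ is an $R$-good form, and $P$ is a compact polyhedron of dimension at most $k$. We work in charts in which $\infty$ is not a parabolic fixed point of $\Gamma$. This property is preserved by Euclidean translations and dilations.

\begin{prop}\label{push}
For every $t>0$ and every Lipschitz map $x\colon P\to\R^{n-1}$, there is a Lipschitz map $x^+\colon P\to\R^{n-1}$ with $|x^+-x|\leq3R^3t$ and with the following property. If $(x(p),t)\in X_{10R}$, then
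\[
(x^+(p),e^{-R}t)\in X_{10R}\qquad\text{and}\qquad f(x^+(p),e^{-R}t)\geq f(x(p),t)+1.
\]
\end{prop}
\begin{proof}
After dilating the chart we may assume that $t=1$. Let $P_0$ be the set of $p\in P$ with $(x(p),1)\in X_{10R}$. By a \emph{cusp point} we will mean the base point of a horoball component of $\Hn\smallsetminus X_{10R}$ of Euclidean diameter greater than $e^{-R}$. These horoballs are at mutual distances at least $20R$, so distinct cusp points are at least $e^{9R}$ apart.

Let $W$ be the set of those bad points and cusp points that lie within $3R^3$ of $x(P_0)$. We check the hypothesis of Lemma \ref{avoid}. Take a ball of radius $4R^3$ containing some $y\in W$. The point $(y,1)$ is within $O(\log R)$ of $X_{10R}$, so it lies in $X_{15R}$. By (G2), applied in the translated chart with centre $(y,1)$, the ball contains at most $R-1$ bad points at mutual distances at least $R^2$. It also contains at most one cusp point, as required.

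Let $x'$ be the map given by Lemma \ref{avoid}, and let $x^+$ be the result of applying Corollary \ref{walk} to $x'$. Then
\[|x^+-x|\leq2R^3+1+D\leq3R^3-1,\]
and the image of $x^+$ is at distance at least $R^2-D>1$ from $W$. Fix $p\in P_0$. It follows that there is no bad point and no cusp point within distance $1$ of $x^+(p)$.

The geodesic from $(x(p),1)$ to $(x'(p),1)$ has length $O(\log R)$, so (G1) applies along it. As $x^+(p)$ is not bad, we obtain
\[
f(x^+(p),e^{-R})-f(x(p),1)\geq R-O(R^{2/3}\log R)\geq1.
\]

Finally, suppose that $(x^+(p),e^{-R})$ lies in a component of $\Hn\smallsetminus X_{10R}$, with base point $y$ and diameter $\delta$. Then $\delta>e^{-R}$, so $y$ is a cusp point, and
\[1<|x^+(p)-y|^2<\delta e^{-R}.\]
Thus $\delta>e^R$. Since $(x(p),1)$ is outside the horoball, $|x(p)-y|^2\geq\delta-1$. Hence
\[
3R^3\geq|x^+(p)-x(p)|\geq\sqrt{\delta-1}-\sqrt{\delta e^{-R}}\geq\tfrac12e^{R/2},
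\]
which is false for large $R$.
\end{proof}

\begin{thm}\label{good sigma}
The character $\phi\colon\Gamma_R\to\R$ given by $\phi(\gamma)=f\circ\gamma-f$ is non-zero and lies in $\Sigma^k(\Gamma_R)$.
\end{thm}
\begin{proof}
Applying Proposition \ref{push} repeatedly to a single point shows that $f$ is unbounded on the cocompact set $X_{10R}$. So $\phi\neq0$.

Let $j<k$, and take a map $S^j\to X_0\cap f^{-1}[0,\infty)$. Extend it to a map from the disc $P$ of dimension $j+1$ to $X_0$, and approximate the extension, within distance $1$, by a Lipschitz map $u\colon P\to X_1$. Choose a chart in which $u=(x,t)$ with $t\leq1$ on $P$. We will sweep the disc downwards, moving each of its points only once the sweep has reached it.

Let $t_i=e^{-iR}$, and let $\chi_i\colon P\to[0,1]$ be a Lipschitz function equal to $1$ where $t\geq t_i$ and to $0$ where $t\leq t_{i+1}$. Set $x_0=x$ and
\[
x_{i+1}=x_i+\chi_i\cdot(x_i^+-x_i),\qquad u_i=\big(x_i,\min\{t,t_i\}\big),
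\]
where $x_i^+$ is given by Proposition \ref{push} for the map $x_i$ and the height $t_i$.

Fix $p\in P$, and let $m$ be the integer with $t_{m+1}<t(p)\leq t_m$. For $i\leq m$ we have $u_i(p)=u(p)$. For $i\geq m$, the points $u_i(p)$ and $u_{i+1}(p)$ have heights in $[t_{i+1},t_i]$, and their first coordinates differ by at most $3R^3t_i$. So \eqref{distance} gives
\[d(u_i(p),u_{i+1}(p))\leq3R\qquad\text{for all }i.\]
In particular $u_{m+1}(p)\in X_{10R}$, and by (G1),
\[f(u_{m+1}(p))\geq f(u(p))-3R^{5/3}.\]
For $i>m$ we have $u_i(p)=(x_i(p),t_i)$ and $u_{i+1}(p)=(x_i^+(p),t_{i+1})$. By Proposition \ref{push} and induction, these points stay in $X_{10R}$, and $f$ increases by at least $1$ at each stage.

Since $P$ is compact, $m$ is bounded independently of $p$. So $f\circ u_N\geq0$ on all of $P$ for some $N$. Concatenate the geodesic homotopies from the given sphere to $u_0|_{\partial P}$, and from $u_i|_{\partial P}$ to $u_{i+1}|_{\partial P}$ for $i<N$, and cap off with $u_N$. By (G1), this is a null-homotopy in
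\[X_{13R}\cap f^{-1}[-7R^{5/3},\infty).\]
Finally, retract $X_{13R}$ onto $X_0$ along the geodesics issuing from the parabolic fixed points. This moves points by at most $13R$ within $X_{13R}$. The definition of $\Sigma^k(\Gamma_R)$ is therefore satisfied for $X=X_0$ and $\lambda=20R^{5/3}$.
\end{proof}

\subsection{Arithmetic manifolds}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be the lattice from Section \ref{sec arithmetic}. The random forms $\omega$ and $-\omega$ of Proposition \ref{good exists} have the same law, so for large $R$ there is a choice of $\xi$ for which both are $R$-good. By Theorem \ref{good sigma}, the set $\Sigma^k(\Gamma_R)\cap-\Sigma^k(\Gamma_R)$ is non-empty. By Theorem \ref{renz} it is open, and so it contains a rational character. After rescaling, this is an epimorphism $\Gamma_R\to\Z$ with kernel of type $\typeF_k$.

We restrict it to $\Gamma_0=\Gamma_R\cap\pi_1(M)$, which has finite index in both groups. The image is still infinite cyclic, and type $\typeF_k$ passes to finite-index subgroups.
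\end{proof}

\subsection{Poincar\'e duality and further consequences}

\begin{proof}[Proof of Theorem \ref{main pd}]
The group $\pi_1(M)$ is virtually RFRS \cite{BHW11,Ago08}. By Theorem \ref{main}, it has an orientation-preserving RFRS subgroup $\Gamma_1$ of finite index and a character $\phi_1$ with $\pm\phi_1\in\Sigma^k(\Gamma_1)$. The $L^2$-Betti number $\beta^{(2)}_i(\Gamma_1)$ is non-zero exactly when $2i=n$, see \cite{Dod79}. Put $m=n$ if $n$ is odd, and $m=n/2-1$ if $n$ is even.

By \cite[Proposition 5.1]{FIK25}, there are a finite-index subgroup $\Gamma_0\leq\Gamma_1$ and an open set $V=-V\subseteq S(\Gamma_0)$, whose closure contains $S(\Gamma_1)$, such that the Novikov homology of $\Gamma_0$ over $\Q$ vanishes up to degree $m$ for every character in $V$. The open set $\Sigma^k(\Gamma_0)\cap-\Sigma^k(\Gamma_0)$ contains $\phi_1|_{\Gamma_0}$, and hence meets $V$. Take a rational character in the intersection, and rescale it to an epimorphism $\phi\colon\Gamma_0\to\Z$. Its kernel is of type $\typeF_k$.

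By \cite[Corollary 3.7]{FIK25}, the vanishing of Novikov homology for $\pm\phi$ holds already over $\Z[1/N]$ for some $N$. The generalised Sikorav theorem \cite[Theorem 2.4]{FIK25} shows that $\ker\phi$ is of type $\typeFP_m(\Z[1/N])$. If $n$ is odd, we apply \cite[Theorem 5.6]{FIK25}: in an orientable Poincar\'e-duality group of dimension $n$ over a commutative ring, such a kernel is an orientable Poincar\'e-duality group of dimension $n-1$ as soon as it is of type $\typeFP_{\lfloor n/2\rfloor}$ over that ring. If $n$ is even, a kernel of type $\typeFP_{n/2}(\Q)$ would force $\beta^{(2)}_{n/2}(\Gamma_0)=0$, by the Mapping Torus Theorem \cite[Theorem 6.4]{Fis24}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main nonhyp}]
Take $\phi\colon\Gamma_0\to\Z$ from Theorem \ref{main}, with $\Gamma_0$ orientation-preserving, and suppose that $K=\ker\phi$ is hyperbolic. Being torsion-free, it has a finite classifying space, so it is a Poincar\'e-duality group of dimension $n-1\geq3$ by \cite{HK07}. Its subgroups of infinite index have cohomological dimension less than $n-1$, by \cite{Str77}. The Mayer--Vietoris sequence then shows that $K$ does not split over a trivial or infinite cyclic subgroup. By the theorem of Paulin and Rips \cite[Corollary 1.3]{BF95}, the group $\mathrm{Out}(K)$ is finite. Hence some element of $\Gamma_0\smallsetminus K$ centralises $K$. This produces a copy of $\Z^2$ in the hyperbolic group $\Gamma_0$, a contradiction.
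\end{proof}

\begin{proof}[Proof of Corollary \ref{main singer}]
The $L^2$-Betti numbers over $\K$ scale with the index \cite[Lemma 6.3]{Fis24}, so we may replace $\pi_1(M)$ by an orientation-preserving subgroup $\Gamma_0$ as in Theorem \ref{main}. The kernel of $\phi$ is of type $\typeFP_k(\K)$ for every field $\K$, so the Mapping Torus Theorem gives the vanishing for $i\leq k$. These numbers are the dimensions of the homology of $\Gamma_0$ with coefficients in a skew-field, so the corresponding cohomology also vanishes in degrees at most $k$. Poincar\'e duality gives the vanishing for $i\geq n-k$.
\end{proof}

\end{document}
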